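\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\On}{\mathcal O_n}
\newcommand{\Jn}{\mathcal J_n}
\newcommand{\FS}{\mathcal{FS}_n}
\newcommand{\cA}{\mathcal A}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bI}{\mathbf I}
\newcommand{\Outn}{\mathrm{Out}(F_n)}
\newcommand{\St}{\mathrm{St}_n}
\newcommand{\Ext}{\operatorname{Ext}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the walls and the boundary of Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bordification of Outer space has $n-1$ walls. We show that deleting any $k$ of them leaves a space which is $(2n-5+k)$-connected at infinity, and that this is sharp. For $k=0$ this is the theorem of Bestvina--Feighn and Bux--Smillie--Vogtmann, and for $k=n-1$ it says that reduced Outer space is $(3n-6)$-connected at infinity. We also show that the simplicial boundary of unreduced Outer space, and hence the complex of free factor systems, is homotopy equivalent to a wedge of $(2n-3)$-spheres.
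\end{abstract}

\maketitle

\section*{Introduction}

The Borel--Serre bordification \cite{BS} of the symmetric space for $SL(n,\Z)$ is a manifold with corners. Its boundary is made of $n-1$ walls, one for each type of maximal parabolic subgroup. Two facts govern its topology: the interior is a Euclidean space, and the boundary has the homotopy type of a wedge of spheres of a single dimension. Lefschetz duality then shows that the compactly supported cohomology of the bordification lies in one degree, so that $SL(n,\Z)$ is a virtual duality group.

For $\Outn$ the conclusion is known, but it was reached without an analogue of either fact. Bestvina and Feighn \cite{BF} bordified reduced Outer space $\On$ and proved by Morse theory that the result is $(2n-5)$-connected at infinity. Bux, Smillie and Vogtmann \cite{BSV} realized this bordification as a complex of polytopes $\Jn\subset\On$ and simplified the proof. Outer space is not a manifold, so Lefschetz duality is not available to relate this theorem to the interior or the boundary; see Wade and Wasserman \cite{WW}.

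Later work has concentrated on the boundary. Vogtmann \cite{V} showed that $\partial\Jn$ is $(n-3)$-connected. Br\"uck and Gupta \cite{BG} showed that the simplicial boundary $\partial\FS$ of unreduced Outer space is $(n-2)$-connected and homotopy equivalent to the complex of free factor systems, and they asked for its homotopy type. The expected answer is a wedge of $(2n-3)$-spheres. Br\"uck, Miller and Piterman \cite{BMP} proved this for a related complex on which $\mathrm{Aut}(F_n)$ acts, and Petersen and Wade \cite{PW} proved an analogue for handlebody groups. Br\"uck \cite{B} reduced the question for $\partial\FS$ to one about $3$-connected graphs, and left it open.

In this paper we prove analogues of both facts. The boundary of $\Jn$ is a union of $n-1$ walls, and we show that deleting any $k$ of them leaves a space which is $(2n-5+k)$-connected at infinity, with compactly supported cohomology concentrated in degree $2n-3+k$ (Theorem~\ref{thm:main}). The bound is sharp for every $k$. The case $k=0$, the only cocompact one, is the theorem of \cite{BF,BSV}. The case $k=n-1$ says that $\On$ is $(3n-6)$-connected at infinity, just like a Euclidean space of the same dimension. We then show that $\partial\FS$ is $(2n-4)$-connected, so that it and the complex of free factor systems are homotopy equivalent to an infinite wedge of $(2n-3)$-spheres (Theorem~\ref{thm:boundary} and Corollary~\ref{cor:module}). Separating edges are essential here: we show that $\partial\Jn$ is not $(n-2)$-connected, so Vogtmann's bound is sharp. We do not determine the full homotopy type of $\partial\Jn$.

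The first theorem uses the norm of Culler and Vogtmann \cite{CV} and the Morse-theoretic scheme of \cite{BF,BSV}. The new ingredient is a sphericity theorem for ascending ideal edges which holds for every ordering of the petals of a rose. The second adapts the method by which Willwacher \cite{W} proved a vanishing theorem for Kontsevich's graph complex. That method concerns unmarked graphs and rational coefficients. We make it work for marked graphs over $\Z$ by choosing an end of the free group.

\section{Background: Outer space and jewels}\label{sec:background}

In this section we fix notation and state the results of \cite{BSV} that we use. Throughout, $n\ge2$.

A \emph{marked graph} is a finite connected graph $G$ with all valences at least three, together with an isomorphism $F_n\cong\pi_1(G)$ given up to conjugation. We suppress the marking and identify isomorphic marked graphs; a marked graph has no non-trivial automorphisms. Let $\sigma(G)$ be the simplex of non-negative edge lengths $x=(x_e)$ with sum $1$. For a subgraph $A$ put $x_A=\sum_{e\in A}x_e$. \emph{Unreduced Outer space} $CV_n$ is the union of the interiors of the $\sigma(G)$, where for a forest $\Phi$ the face $x_\Phi=0$ of $\sigma(G)$ is identified with $\sigma(G/\Phi)$. The graphs with no separating edge form \emph{reduced Outer space} $\On$. Both spaces are contractible of dimension $3n-4$, and $\Outn$ permutes their simplices with finite stabilizers and finitely many orbits \cite{CV}. Until Section~\ref{sec:boundary}, marked graphs have no separating edges.

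A subgraph is \emph{core} if each of its edges lies on a cycle in it. Its \emph{rank} is its first Betti number. Fix rapidly increasing constants $0=c_0<c_1<\dots<c_n=1$ as in \cite[Section 2]{BSV}. The \emph{jewel} of $G$ is the polytope
\[
J(G)=\{x\in\sigma(G)\mid x_A\ge c_{\operatorname{rank}A}\text{ for all proper core subgraphs }A\neq\emptyset\},
\]
and $\Jn$ is the union of the jewels. We call the faces of jewels \emph{cells}.

\begin{enumerate}
\item[(J1)] \cite[Section 2.1]{BSV} The locally finite cell complex $\Jn$ is an equivariant deformation retract of $\On$. For a forest $\Phi$, the face $x_\Phi=0$ of $J(G)$ is $J(G/\Phi)$.
\item[(J2)] \cite[Corollary 2.3, Proposition 7.1, Remark 7.2]{BSV} The vertices of $\Jn$ are the marked roses with ordered petals, $v=(\rho;e_1,\dots,e_n)$; the petal $e_i$ has length $c_i-c_{i-1}$. If $\rho=G/T$ for a maximal tree $T$, then $J(G)$ is simple at $v$. The defining inequalities that are equalities at $v$ give its facets there. They are $x_t=0$ for $t\in T$ and $x_{S_r}=c_r$ for $1\le r\le n-1$, where $S_r$ is the largest core subgraph of $T\cup e_1\cup\dots\cup e_r$.
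\item[(J3)] \cite[Theorems 7.12 and 7.13]{BSV} There is an equivariant homeomorphism from $\Jn$ to the Bestvina--Feighn bordification which carries the union of the interiors of the jewels onto $\On$.
\end{enumerate}

A locally compact space $X$ is \emph{$k$-connected at infinity} if every compact set $C$ lies in a compact set $C'$ such that all maps $S^j\to X-C'$ with $j\le k$ are null-homotopic in $X-C$. A complex is \emph{$k$-spherical} if it is $(k-1)$-connected and has dimension at most $k$. The empty complex is $(-1)$-spherical. The join of a $k$-spherical and an $l$-spherical complex is $(k+l+1)$-spherical.

\section{Walls and partial bordifications}

For $1\le r\le n-1$, the \emph{wall} $\partial_r\Jn$ is the set of points of $\Jn$ at which some core subgraph of rank $r$ has volume exactly $c_r$. The union of the walls is the boundary $\partial\Jn$.

Membership in a wall may be tested in any jewel containing the point. Indeed, suppose $x\in J(G)$ and $x_\Phi=0$. If $A\subset G$ is core of rank $r$ and volume $c_r$, then its image in $G/\Phi$ is core of rank at least $r$ and volume $c_r$, hence of rank exactly $r$. Conversely, if $A'\subset G/\Phi$ is core, then the largest core subgraph of $A'\cup\Phi$ has the same rank and volume as $A'$. Thus $\partial_r\Jn$ is a subcomplex, and it meets $J(G)$ in the union of the faces $x_A=c_r$ with $A$ core of rank $r$.

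For $K\subseteq\{1,\dots,n-1\}$ define the \emph{partial bordification}
\[
\Jn^K=\Jn-\bigcup_{r\in K}\partial_r\Jn .
\]
By (J3), these spaces interpolate between the bordification, for $K=\emptyset$, and $\On$, for $K=\{1,\dots,n-1\}$. The next two sections prove the following.

\begin{theorem}\label{thm:main}
Let $K\subseteq\{1,\dots,n-1\}$ and $d=2n-3+|K|$. Then $\Jn^K$ is $(d-2)$-connected at infinity but not $(d-1)$-connected at infinity. The group $H^j_c(\Jn^K;\Z)$ is zero for $j\ne d$, and is non-zero and free abelian for $j=d$.
\end{theorem}

\begin{corollary}
Reduced Outer space $\On$ is $(3n-6)$-connected at infinity, and its compactly supported cohomology is concentrated in the top degree $3n-4$.
\end{corollary}

\section{The Morse function and ascending links}\label{sec:morse}

We work directly on $\Jn$, since the complex of roses used in \cite{BSV} forgets the walls.

\subsection{Ideal edges and weights}

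We recall the description of blowups from \cite{CV} and \cite[Section 5]{BSV}. Let $\rho$ be a marked rose with half-edges $E=\{e_1,\bar e_1,\dots,e_n,\bar e_n\}$. A partition of $E$ into two sides \emph{splits} $e_i$ if it separates $e_i$ from $\bar e_i$. It is an \emph{ideal edge} if it splits some petal and each side has at least two elements. Two partitions are \emph{compatible} if a side of one misses a side of the other. Let $\bI(\rho)$ be the complex whose simplices are the sets of pairwise compatible ideal edges. Its simplices $\cA$, including the empty one, correspond bijectively to the marked graphs $\rho^\cA$ that collapse to $\rho$. The elements of $\cA$ are the edges of the collapsed tree, and $\alpha\in\cA$ lies on the cycle formed by $e_i$ and this tree exactly when $\alpha$ splits $e_i$.

List the non-trivial conjugacy classes of $F_n$ as $w_1,w_2,\dots$, and let $\ell_i$ be the word length of $w_i$. For an edge $e$ of a marked graph, let $|e|_i$ be the number of times the immersed loop representing $w_i$ crosses $e$. For a fixed marked graph the ratios $|e|_i/\ell_i$ are bounded. So for any numbers $a_i\in(0,2^{-i}/\ell_i)$ we can define the \emph{weight}
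\[
\|e\|=\sum_i a_i|e|_i .
\]
It does not change when a forest not containing $e$ is collapsed. For a rose, let $\|\rho\|$ be the sum of the weights of the petals.

\begin{lemma}\label{lem:generic}
For each $N$ only finitely many roses have $\|\rho\|\le N$. The $a_i$ can be chosen so that distinct edges of any marked graph have distinct weights.
\end{lemma}

\begin{proof}
By \cite[Lemma 4.1]{BSV} there is a finite set of conjugacy classes whose total length is below any given bound in only finitely many roses. This gives the first statement. By \cite[Lemma 5.2]{BSV}, distinct edges $e,f$ of a marked graph satisfy $|e|_i\ne|f|_i$ for some $i$. If the $a_i$ are chosen independently and uniformly from their intervals, then $\|e\|=\|f\|$ has probability zero. There are only countably many pairs $e,f$.
\end{proof}

Fix such a choice. The \emph{star graph} of $w_i$ in $\rho$ has vertex set $E$. It has one edge for each passage of the immersed loop through the vertex of $\rho$, joining the two half-edges used. For $A\subseteq E$, count the edges of this graph between $A$ and $E-A$, multiply by $a_i$ and sum over $i$ to obtain a number $\|A\|$. Then $\|\{e\}\|=\|\{\bar e\}\|=\|e\|$ for each petal, and $\|A\|=\|\alpha\|$ if $A$ is a side of an ideal edge $\alpha$. Checking one edge of a star graph at a time shows that this function is \emph{symmetric} and \emph{submodular}:
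\begin{equation}\label{eq:sub}
\|A\|=\|A^c\|,\qquad \|A\cap B\|+\|A\cup B\|\le\|A\|+\|B\|.
\end{equation}

\subsection{The Morse function}

Define $h\colon\Jn\to\R$ by $h(x)=\sum_e\|e\|x_e$. This is linear on each cell. By Lemma~\ref{lem:generic} and (J2), only finitely many vertices lie below any given height.

\begin{definition}
Let $v=(\rho;e_1,\dots,e_n)$ be a vertex. Its \emph{descent set} is $D(v)=\{r\mid\|e_r\|>\|e_{r+1}\|\}$. The \emph{type} of an ideal edge $\alpha$ is the least $i$ such that $\alpha$ splits $e_i$, and $\alpha$ is \emph{ascending} if $\|\alpha\|>\|e_i\|$ for this $i$. Let $\bZ(v)$ be the full subcomplex of $\bI(\rho)$ on the ascending ideal edges.
\end{definition}

\begin{lemma}\label{lem:link}
The cells containing $v$ can be labelled $Q(R,\cA)$, where $R\subseteq\{1,\dots,n-1\}$ and $\cA$ is a possibly empty simplex of $\bI(\rho)$, so that:
\begin{enumerate}
\item $Q(R,\cA)$ has dimension $|R|+|\cA|$, and inclusion of cells is inclusion of labels;
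\item $Q(R,\cA)\subseteq\partial_r\Jn$ if and only if $r\notin R$;
\item $h$ is non-constant on each edge at $v$, and its minimum on $Q(R,\cA)$ is at $v$ if and only if $R\subseteq D(v)$ and every element of $\cA$ is ascending.
\end{enumerate}
\end{lemma}

\begin{proof}
A cell containing $v$ lies in a unique smallest jewel $J(\rho^\cA)$, and lies in none of its facets $x_\alpha=0$. By (J2) it is therefore cut out by the equations $x_{S_r}=c_r$ for $r\notin R$, for a unique set $R$. Here $S_r$ consists of $e_1,\dots,e_r$ and the elements of $\cA$ of type at most $r$. This description is compatible with collapsing elements of $\cA$, so (1) and (2) follow from (J2).

Along the edge $Q(\{r\},\emptyset)$, the petal $e_r$ grows and $e_{r+1}$ shrinks at the same rate, so $h$ has slope $\|e_r\|-\|e_{r+1}\|$. Along $Q(\emptyset,\{\alpha\})$ every $x_{S_r}$ is constant. So if $\alpha$ has type $i$ it grows at the expense of $e_i$, and the slope is $\|\alpha\|-\|e_i\|$. These slopes are non-zero. A linear function on a polytope has its minimum at a vertex exactly when it decreases along no edge leaving that vertex, which gives (3).
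\end{proof}

\subsection{Ascending links}

In Section~\ref{sec:proof} we will prove the following.

\begin{theorem}\label{thm:link}
For every vertex $v$ of $\Jn$, the complex $\bZ(v)$ is $(2n-4)$-spherical.
\end{theorem}

When $D(v)=\emptyset$, an ideal edge is ascending exactly when it outweighs some petal that it splits, and the theorem is \cite[Theorem 6.7]{BSV}. For $\Jn^K$ the vertices that matter are those with $D(v)=K$, as we now show.

Fix $K$ and put $B=\bigcup_{r\in K}\partial_r\Jn$. List the vertices as $v_0,v_1,\dots$ in order of non-decreasing height. By Lemma~\ref{lem:link}(3), each cell has a unique lowest vertex. Let $Y_i$ be the union of $B$ and the cells whose lowest vertex is some $v_j$ with $j\ge i$. Then
\[
\Jn=Y_0\supseteq Y_1\supseteq\cdots
\]
are subcomplexes with intersection $B$, and each omits only finitely many cells.

\begin{lemma}\label{lem:cone}
Let $v=v_i$. If $K\not\subseteq D(v)$ then $Y_i=Y_{i+1}$. Otherwise $Y_i$ is obtained from $Y_{i+1}$ by coning off a subcomplex
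\[
\Lambda\cong S^{|K|-1}*\Delta*\bZ(v),
\]
where $\Delta$ is the possibly empty simplex with vertex set $D(v)-K$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:link}, the cells of $Y_i$ not in $Y_{i+1}$ are the $Q(R,\cA)$ with $K\subseteq R\subseteq D(v)$ and $\cA$ a possibly empty simplex of $\bZ(v)$. This gives the first statement.

Suppose $K\subseteq D(v)$ and put $c=Q(K,\emptyset)$. The cells just listed all contain $c$. Conversely, a cell of $Y_i$ containing $c$ contains $v$ and does not lie in $B$, so it is not in $Y_{i+1}$. Thus $Y_{i+1}$ is the complement in $Y_i$ of the open star of $c$. The closed star is the cone, from an interior point of $c$, on the union $\Lambda$ of its cells that do not contain $c$. Being the link of that point, $\Lambda$ is homeomorphic to the join of $\partial c\cong S^{|K|-1}$ with the link $\Delta*\bZ(v)$ of $c$ in $Y_i$.
\end{proof}

\begin{lemma}\label{lem:push}
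For every open set $U\subseteq\Jn$, the inclusion $U-B\to U$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
Send the barycenter of each cell to the barycenter of the smallest jewel containing it, and extend linearly over the barycentric subdivision. This gives a map $s\colon\Jn\to\Jn$ taking each $J(G)$ into the convex set $J(G)-\partial\Jn$, on which all the inequalities $x_A\ge c_{\operatorname{rank}A}$ are strict. Hence $s_t(x)=(1-t)x+ts(x)$ misses $B$ for $t>0$. A map $(D^j,S^{j-1})\to(U,U-B)$ has compact image, so following $s_t$ for a short time deforms it, as a map of pairs, into $U-B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The complex $\Lambda$ in Lemma~\ref{lem:cone} is contractible if $D(v)\supsetneq K$. If $D(v)=K$ it is $(d-1)$-spherical, by Theorem~\ref{thm:link}. So $H_*(Y_i,Y_{i+1})$ is finitely generated, free and concentrated in degree $d$. If $d\ge3$ then $\Lambda$ is simply connected, and $\pi_1(Y_{i+1})\cong\pi_1(Y_i)$ by van Kampen's theorem. Since $Y_0$ is contractible, induction and the Hurewicz theorem show that every $Y_i$ is $(d-2)$-connected.

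A compact set $C\subseteq\Jn^K$ misses $Y_i$ for all large $i$. It then misses some open neighborhood $U$ of $Y_i$ that deformation retracts to $Y_i$. The set $C'=\Jn-U$ is a compact subset of $\Jn^K$ containing $C$. Its complement in $\Jn^K$ is $U-B$, which is weakly equivalent to $Y_i$ by Lemma~\ref{lem:push}. Hence $\Jn^K$ is $(d-2)$-connected at infinity.

The finitely supported cellular cochains of $(\Jn,B)$ compute $H_c^*(\Jn^K)$, so $H_c^*(\Jn^K)=\varinjlim H^*(\Jn,Y_i)$. By induction these groups vanish outside degree $d$, and there are split exact sequences
\[
0\to H^d(\Jn,Y_i)\to H^d(\Jn,Y_{i+1})\to H^d(Y_i,Y_{i+1})\to0 .
\]
Therefore $H_c^d(\Jn^K)$ is isomorphic to the free abelian group
\[
\bigoplus_{D(v)=K}\widetilde H^{2n-4}(\bZ(v)).
\]

To see that this is non-zero, choose $\rho$ with $\|\rho\|$ minimal. If $\alpha$ splits $e$, then collapsing $e$ in $\rho^{\{\alpha\}}$ gives a rose of weight $\|\rho\|+\|\alpha\|-\|e\|$, so $\|\alpha\|>\|e\|$. Every subset of $\{1,\dots,n-1\}$ is the descent set of a permutation, so the petals can be ordered to give a vertex $v$ with $D(v)=K$. Then $\bZ(v)=\bI(\rho)$. The ideal edges splitting $e_1$ correspond to the proper non-empty subsets of $E-\{e_1,\bar e_1\}$, and span a $(2n-4)$-sphere. This sphere has top dimension, so the summand for $v$ is non-zero.

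It follows that $\widetilde H_{d-1}(Y_i)\ne0$ for large $i$. For $j\ge i$ the map $\widetilde H_{d-1}(Y_j)\to\widetilde H_{d-1}(Y_i)$ is onto, and its domain is generated by spheres because $Y_j$ is $(d-2)$-connected. Passing to the sets $U-B$, we conclude that $\Jn^K$ is not $(d-1)$-connected at infinity.
\end{proof}

\section{Proof of Theorem~\ref{thm:link}}\label{sec:proof}

We first treat the partitions that separate one fixed pair of points, and then add the others by induction.

\subsection{A convexity lemma}

The following is a form of \cite[Proposition 6.11]{BSV}. We derive it from a theorem of Lov\'asz \cite{L}. Let $f$ be a submodular function on the subsets of a finite set $Y$, with $f(\emptyset)=0$, and write $1_P$ for the characteristic vector of $P\subseteq Y$. Let $\hat f$ be the function on $\R_{\ge0}^Y$ which satisfies $\hat f(1_P)=f(P)$ and is linear on the cone spanned by each chain of subsets. Lov\'asz's theorem says that $\hat f$ is convex.

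\begin{lemma}\label{lem:convex}
Let $f$ be a submodular function on the subsets of a set $Y$ with $p\ge1$ elements, and suppose $f(\emptyset),f(Y)\ge0$. Then the order complex $Z$ of the proper non-empty subsets $P$ with $f(P)\ge0$ is $(p-2)$-spherical.
\end{lemma}

\begin{proof}
If $f\ge0$ everywhere then $Z$ is a $(p-2)$-sphere. We show that otherwise it is contractible.

Lowering $f(\emptyset)$ and $f(Y)$ to $0$ preserves submodularity, so assume both vanish. Then $\hat f$ descends to a convex, positively homogeneous function on $\R^Y/\R1_Y$, which is therefore subadditive. In this space let $N=\{x\ne0\mid\hat f(x)\ge0\}$, and choose $u$ with $\hat f(u)<0$. If $\hat f(x)\ge0$ and $0<t\le1$, then
\[
\hat f\big((1-t)x-tu\big)\ge(1-t)\hat f(x)-t\hat f(u)>0 .
\]
So $N$ contains $-u$ and is star-shaped about it.

Each $x\ne0$ is uniquely a positive combination of vectors $1_P$, with $P$ running over a chain of proper non-empty subsets. If $x\in N$, at least one of these has $f(P)\ge0$. Shrinking to zero the coefficients of those with $f(P)<0$ does not decrease $\hat f$. It therefore deformation retracts $N$ onto a copy of $Z\times(0,\infty)$.
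\end{proof}

\subsection{Complexes of good partitions}

The induction needs a statement that survives the identification of several half-edges to a point. Let $V$ be a finite set, with a function $\|\cdot\|$ on its subsets satisfying \eqref{eq:sub}. Suppose we are given an ordered list of \emph{demands} $(x_i,y_i,\lambda_i)$, where $x_i\ne y_i$ are in $V$ and $\lambda_i\in\R$. Different demands may share endpoints.

\begin{definition}
A set $A\subseteq V$, or the partition $\{A,A^c\}$, is \emph{good} if it separates $x_i$ from $y_i$ for some $i$, and $\|A\|\ge\lambda_i$ for the least such $i$. Let $\bZ(V)$ be the complex whose simplices are the sets of pairwise compatible good partitions with at least two elements on each side.
\end{definition}

\begin{theorem}\label{thm:general}
If $|V|\ge3$ and every singleton is good, then $\bZ(V)$ is $(|V|-4)$-spherical.
\end{theorem}

Theorem~\ref{thm:link} is the case $V=E$ with demands $(e_i,\bar e_i,\|e_i\|)$, since an ideal edge never has the same weight as a petal.

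\begin{proof}
We use induction on $|V|$. If $|V|=3$ the complex is empty, so assume $|V|\ge4$. Let $(x,y,\lambda)$ be the first demand and put $Y=V-\{x,y\}$. Since $\{x\}$ and $\{y\}$ are good, both have weight at least $\lambda$.

Call a vertex of $\bZ(V)$ \emph{transverse} if it separates $x$ from $y$. One of its sides is then $\{x\}\cup P$ for a proper non-empty subset $P$ of $Y$. Call the other vertices \emph{lateral}, and identify each with its side $L\subseteq Y$. Compatibility is as follows:
\begin{itemize}
\item two transverse vertices are compatible when their sets $P$ are nested;
\item two lateral vertices are compatible when they are nested or disjoint;
\item $L$ is compatible with $\{x\}\cup P$ when $L\subseteq P$ or $L\cap P=\emptyset$.
\end{itemize}

A simplex $\sigma$ determines a partition $\pi(\sigma)$ of $Y$, whose blocks are the maximal lateral vertices of $\sigma$ and the remaining singletons. All these blocks are good. If $\sigma'$ is a face of $\sigma$ then $\pi(\sigma')$ refines $\pi(\sigma)$. List the partitions of $Y$ into good blocks so that each comes after all its proper refinements. We build $\bZ(V)$ by adding, for each $\pi$ in turn, the simplices with $\pi(\sigma)=\pi$.

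Suppose $\pi$ has $p$ blocks, of which $L_1,\dots,L_q$ are not singletons. A simplex with $\pi(\sigma)=\pi$ consists of $\tau=\{L_1,\dots,L_q\}$ together with an arbitrary, possibly empty, simplex of
\[
M=Z_\pi*Z_1*\dots*Z_q .
\]
Here $Z_\pi$ is spanned by the transverse vertices for which $P$ is a union of blocks, and $Z_j$ is spanned by the lateral vertices properly contained in $L_j$.

Apply Lemma~\ref{lem:convex} to the set of blocks, with $f(P)=\|\{x\}\cup P\|-\lambda$. The hypotheses hold because $f(\emptyset)=\|\{x\}\|-\lambda$ and $f(Y)=\|\{y\}\|-\lambda$. So $Z_\pi$ is $(p-2)$-spherical.

Let $V_j$ be obtained from $V$ by identifying $V-L_j$ to a point. Give it the induced weights and demands, discarding the demands with both ends outside $L_j$. A subset of $V_j$ is good exactly when its preimage in $V$ is good. Hence $Z_j=\bZ(V_j)$, and the new singleton is good because $L_j$ is. Since $3\le|V_j|=|L_j|+1<|V|$, the complex $Z_j$ is $(|L_j|-3)$-spherical by induction.

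The first partition in the list is the one into singletons. It contributes $Z_\pi$, which is $(|V|-4)$-spherical. For each later partition we have $q\ge1$, and we attach the contractible complex $\tau*M$ along $\partial\tau*M$. The latter is a join of $q+2$ spherical complexes. As $\sum_j|L_j|+p-q=|V|-2$, it is spherical of dimension
\[
(q-2)+(p-2)+\sum_{j=1}^q(|L_j|-3)+(q+1)=|V|-5 .
\]
So the complex remains $(|V|-4)$-spherical at each stage.
\end{proof}

\section{The simplicial boundary}\label{sec:boundary}

From now on marked graphs may have separating edges. Adding the missing faces of the simplices of $CV_n$ gives the free splitting complex $\FS$, which is contractible \cite{H}. The added faces form the \emph{simplicial boundary} $\partial\FS$. By \cite[Theorem B]{BG}, it is $(n-2)$-connected and homotopy equivalent to the complex of free factor systems. The latter has dimension $2n-3$ \cite[Proposition 6.1]{HM}.

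\begin{theorem}\label{thm:boundary}
The complex $\partial\FS$ is $(2n-4)$-connected. Hence it and the complex of free factor systems of $F_n$ are homotopy equivalent to a wedge of $(2n-3)$-spheres.
\end{theorem}

We will construct a double complex $W$ and compute its homology in two ways.

\subsection{Chain complexes of graphs}

An \emph{orientation} of a graph with $k$ edges is a generator $\pm e_1\wedge\dots\wedge e_k$ of the top exterior power of the free abelian group on its edges. Collapsing $e$ takes the orientation $e\wedge\omega$ to $\omega$. Let $C_k$ be generated by the oriented marked graphs with $k$ edges, where reversing the orientation changes the sign. Let $\partial$ be the sum of the collapses of the edges that are not loops. Collapsing a loop gives a face in $\partial\FS$, so $C$ is the chain complex of $(\FS,\partial\FS)$ with degrees raised by one. Thus
\begin{equation}\label{eq:C}
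H_k(C)\cong\widetilde H_{k-2}(\partial\FS).
\end{equation}

A \emph{based graph} is a finite connected graph $G$ with a vertex $p$ and an isomorphism $F_n\cong\pi_1(G,p)$, such that all vertices other than $p$ have valence at least three. We allow $p$ to have valence one or two. Again we identify isomorphic objects, and there are no non-trivial automorphisms. Let $H(G)$ be the set of half-edges at $p$.

For an edge $e$ which is not a loop, define $\kappa_e\colon H(G/e)\to H(G)$ as follows. If $e$ joins $p$ to a vertex $u$, the half-edges inherited from $u$ are sent to the half-edge of $e$ at $p$. In all other cases a half-edge is sent to itself. The map $\kappa_e$ is onto.

Fix an end $\xi$ of $F_n$. The universal cover of a based graph is a tree with a base vertex and a free cocompact action of $F_n$, so its ends are canonically the ends of $F_n$. The ray from the base vertex to $\xi$ begins with a half-edge, which projects to an element $\xi(G)\in H(G)$. Collapsing the lifts of $e$ takes this ray to the corresponding ray for $G/e$. Therefore
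\begin{equation}\label{eq:end}
\kappa_e(\xi(G/e))=\xi(G).
\end{equation}

\begin{definition}
For $r\ge1$, let $W_{k,r}$ be generated by the oriented based graphs $G$ with $k$ edges, together with an ordered partition $(H_1,\dots,H_r)$ of $H(G)$ into non-empty blocks such that $\xi(G)\in H_1$. As before, reversing the orientation changes the sign.
\end{definition}

Define $\partial\colon W_{k,r}\to W_{k-1,r}$ as the sum of the collapses of the non-loop edges $e$, with the partition pulled back by $\kappa_e$. By \eqref{eq:end} this respects the condition on $H_1$. Two edges can be collapsed in succession exactly when they form a forest, and then the two orders give the same result with opposite signs. So $\partial^2=0$. Define $\delta=\sum_{i=1}^{r-1}(-1)^{i-1}\delta_i$, where $\delta_i$ merges $H_i$ with $H_{i+1}$. Then $\delta^2=0$ and $\delta$ commutes with $\partial$.

Let $W$ be the total complex, in which $W_{k,r}$ has degree $k+r$ and the differential is $\partial+(-1)^k\delta$. Both $k$ and $r$ are bounded, so the filtrations used below are finite. Without the marking and the condition on $H_1$, this is the kind of complex used in \cite{W}.

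\subsection{Merging blocks}

\begin{lemma}\label{lem:merge}
For all $m$ we have $H_m(W)\cong H_{m-2}(C)$.
\end{lemma}

\begin{proof}
A collapse never lowers the valence of $p$, so the generators with $|H(G)|\ge2$ span a subcomplex $W'$. Fix such a graph $G$, and record $(H_1,\dots,H_r)$ by the chain of sets $H_1\cup\dots\cup H_i$ for $1\le i<r$. The generators with this graph then form, under $\delta$, the augmented chain complex of the poset of proper subsets of $H(G)$ containing $\xi(G)$. This poset has the least element $\{\xi(G)\}$, so that complex is acyclic. Filtering by $k$ shows that $W'$ is acyclic.

In a generator of $W/W'$ we have $r=1$, and $p$ is the free end of an edge $t$. Delete $p$ and $t$, and erase the other endpoint of $t$ if it has become bivalent. This leaves a marked graph $\bar G$. The lift of $t$ at the base vertex of the universal cover is attached to the universal cover $T$ of $\bar G$, either at a vertex or at the midpoint of an edge. Conversely, $\bar G$ and this cell of $T$ determine the based graph. Different cells give different based graphs, since $T$ has no non-trivial $F_n$-equivariant automorphism. So, up to sign, the generators of $W/W'$ are the pairs consisting of a marked graph $\bar G$ and a cell of its universal cover.

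If the cell is an edge, then collapsing the two halves into which $t$ divides it gives its two endpoints, with opposite signs. Every other term of the differential collapses an edge of $\bar G$ and preserves the dimension of the cell. (Collapsing $t$ gives an element of $W'$.) Define $\phi\colon W/W'\to C$ by sending $(G,\omega\wedge t)$ to $(\bar G,\omega)$ if the cell is a vertex, and to zero if it is an edge. Then $\phi$ is a chain map which lowers degree by two.

Filter both complexes by the number of edges of $\bar G$. On the graded pieces, $\phi$ is the direct sum over all $\bar G$ of the augmentations $C_*(T)\to\Z$. These are isomorphisms on homology because $T$ is a tree. Hence so is $\phi$.
\end{proof}

\subsection{Collapsing edges}

The cancellation in the next proof is the one used to compute the cohomology of Kontsevich's operad of graphs \cite{K}; see Lambrechts and Voli\'c \cite{LV}.

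\begin{lemma}\label{lem:collapse}
If $r\le n$ then the complex $(W_{*,r},\partial)$ is acyclic.
\end{lemma}

\begin{proof}
Picture a generator with $p$ cut into $r$ \emph{external} vertices $p_1,\dots,p_r$, where $p_i$ carries the half-edges in $H_i$. Call the other vertices \emph{internal}. In this picture $\partial$ collapses those non-loop edges that have an internal endpoint.

Let $L_i\subseteq H_i$ consist of the half-edges whose edge does not lead to any $p_j$ with $j>i$. A loop at $p_i$ contributes two elements to $L_i$. Call $p_i$ \emph{tame} if $L_i$ is empty or is a single half-edge leading to some $p_j$ with $j<i$. If $p_i$ is not tame then either
\begin{enumerate}
\item[(a)] $L_i$ is a single half-edge leading to an internal vertex, or
\item[(b)] $L_i$ has at least two elements.
\end{enumerate}
A tame vertex is adjacent to no internal vertex, so it stays tame under every collapse. The generators in which $p_{i+1},\dots,p_r$ are tame therefore span a subcomplex $N_i$, and
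\[
N_0\subseteq N_1\subseteq\dots\subseteq N_r=W_{*,r}.
\]

Suppose all external vertices are tame. Since $G$ is connected it has no internal vertex, so it has exactly $n$ edges. But $p_1$ has no edge to itself, and each other $p_i$ has at most one edge to $\{p_1,\dots,p_i\}$. This gives $n\le r-1$, contrary to hypothesis. Thus $N_0=0$.

It remains to show that each $N_i/N_{i-1}$ is acyclic. This quotient is spanned by the generators of $N_i$ in which $p_i$ is of kind (a) or (b). In these, no internal vertex is adjacent to any $p_j$ with $j>i$. So collapsing an edge at $p_i$ replaces one element of $L_i$ by at least two, and any other collapse leaves $L_i$ unchanged. It follows that the generators of kind (b) span a subcomplex. It also follows that the boundary of a generator of kind (a) has exactly one term of kind (b), given by collapsing the edge in $L_i$.

This collapse is a bijection from oriented generators of kind (a) to oriented generators of kind (b). Its inverse moves the half-edges of $L_i$ to a new internal vertex and joins that vertex to $p_i$ by a new edge. The new vertex has valence at least three, the collapse determines the marking, and the condition $\xi(G)\in H_1$ persists by \eqref{eq:end}. Hence $N_i/N_{i-1}$ is the mapping cone of an isomorphism, and is acyclic.
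\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
The generators with $r\le n$ span a subcomplex of $W$. Filtering it by $r$ and applying Lemma~\ref{lem:collapse} shows that it is acyclic. Every other generator has $r\ge n+1$ and $k\ge n$, so it has degree at least $2n+1$. Thus $H_m(W)=0$ for $m\le2n$. By Lemma~\ref{lem:merge} and \eqref{eq:C},
\[
\widetilde H_j(\partial\FS)\cong H_{j+4}(W)=0\qquad\text{for }j\le2n-4 .
\]
For $n=2$ this is the required connectivity. For $n\ge3$ the complex $\partial\FS$ is simply connected by \cite[Theorem B]{BG}, and the Hurewicz theorem applies. Finally, a $(2n-4)$-connected complex of dimension $2n-3$ is homotopy equivalent to a wedge of $(2n-3)$-spheres.
\end{proof}

\section{The homology of the boundary}

\subsection{The unreduced boundary}

Let $\St=\widetilde H_{2n-3}(\partial\FS)$, a free abelian group with an action of $\Outn$. To study it we need the cohomological part of Theorem~\ref{thm:main} for unreduced Outer space.

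\begin{proposition}\label{prop:unreduced}
The group $H_c^j(CV_n;\Z)$ is non-zero if and only if $j=3n-4$.
\end{proposition}

\begin{proof}
The non-separating edges of a marked graph $G$ have distinct weights, and the separating edges lie in every maximal tree. So $G$ has a unique maximal tree $T$ of greatest weight. By the exchange criterion for spanning trees, $T$ is characterized by the condition that each of its edges outweighs every petal of $G/T$ that it splits.

List the roses as $\rho_0,\rho_1,\dots$ in order of non-decreasing weight. Let $X_i$ be the subcomplex of $\FS$ consisting of $\partial\FS$ and the simplices $\sigma(G)$ whose lightest rose $G/T$ is some $\rho_j$ with $j\ge i$. Then $H_c^*(CV_n)=\varinjlim H^*(\FS,X_i)$.

On the set $E$ of half-edges of $\rho_i$, take the demands $(e,\bar e,\|e\|)$ in order of decreasing weight, followed by $(x,y,0)$ for all pairs $x\ne y$. The good partitions are exactly those that outweigh every petal they split, including those that split none. So the simplices of $X_i$ not in $X_{i+1}$ are the joins of $\sigma(\rho_i)$ with the possibly empty simplices of $\bZ(E)$. Hence
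\[
H^j(X_i,X_{i+1})\cong\widetilde H^{j-n}(\bZ(E)).
\]
By Theorem~\ref{thm:general} this vanishes unless $j=3n-4$. For $i=0$ and $j=3n-4$ it is non-zero, since $\bZ(E)$ then contains the sphere of all partitions splitting a given petal. The exact sequences of the triples $(\FS,X_i,X_{i+1})$ finish the proof.
\end{proof}

\begin{corollary}\label{cor:module}
Let $\Gamma$ be a torsion-free subgroup of finite index in $\Outn$. Then $\St$ has a resolution of length $n-2$ by finitely generated projective $\Z\Gamma$-modules, and $\Ext^i_{\Z\Gamma}(\St,\Z\Gamma)$ is non-zero exactly when $i=n-2$. Moreover $\St$ has infinite rank, so the wedge in Theorem~\ref{thm:boundary} has infinitely many spheres.
\end{corollary}

\begin{proof}
The chains of $(\FS,\partial\FS)$ form a complex of finitely generated free $\Z\Gamma$-modules in dimensions $n-1,\dots,3n-4$. By Theorem~\ref{thm:boundary} its only homology is $\St$, in dimension $2n-2$. Exactness below that dimension lets us split off a contractible summand, leaving the required resolution. Applying $\operatorname{Hom}_{\Z\Gamma}(-,\Z\Gamma)$ to the chains gives the finitely supported cochains. Therefore
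\[
\Ext^i_{\Z\Gamma}(\St,\Z\Gamma)\cong H_c^{2n-2+i}(CV_n),
\]
and Proposition~\ref{prop:unreduced} gives the second statement.

If $\St$ had finite rank $m$, then $\operatorname{Hom}_\Z(\St,\Z\Gamma)$ would be a free $\Z\Gamma$-module of rank $m$. The group above would then be $H^i(\Gamma;\Z\Gamma)^m\cong H_c^i(\Jn)^m$. By Theorem~\ref{thm:main} this is zero for $i=n-2$, a contradiction.
\end{proof}

\begin{remark}
For any subgroup $\Gamma\le\Outn$ and any $\Gamma$-module $M$, Theorem~\ref{thm:boundary} gives
\[
H_j^\Gamma(\FS,\partial\FS;M)\cong H_{j-2n+2}(\Gamma;\St\otimes M).
\]
For $\Gamma=\Outn$ and $M=\mathbb Q$ the left side is the homology of the commutative graph complex \cite{CoV}, and its vanishing for $j<2n-2$ is Willwacher's theorem \cite{W}. The connection between sphericity and graph homology is discussed in \cite{BMP,B}.
\end{remark}

\subsection{The reduced boundary}

Vogtmann \cite{V} asked whether her bound for the connectivity of $\partial\Jn$ is sharp. The classical relation among logarithmic forms on a hyperplane complement shows that it is. In particular Theorem~\ref{thm:boundary} fails for $\partial\Jn$.

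\begin{proposition}
The group $\widetilde H_{n-2}(\partial\Jn)$ is non-zero.
\end{proposition}

\begin{proof}
The cells of $\Jn$ not contained in $\partial\Jn$ are the jewels. So the chain complex of $(\Jn,\partial\Jn)$ is, up to the shift in degree, the subcomplex of $C$ spanned by graphs with no separating edge. Thus $\widetilde H_{n-2}(\partial\Jn)\cong H_{n-1}(\Jn,\partial\Jn)$ is generated by the oriented roses, with one relation for each such graph with $n+1$ edges.

A directed edge $e_i$ defines a linear form $\lambda_i$ on $H_1(F_n;\R)=\R^n$, by counting crossings with sign. This form is non-zero when $e_i$ does not separate. Send the rose with orientation $e_1\wedge\dots\wedge e_n$ to the rational function
\[
\frac{\det(\lambda_1,\dots,\lambda_n)}{\lambda_1\cdots\lambda_n},
\]
which is non-zero and independent of the directions of the petals. For a graph with edges $e_0,\dots,e_n$, Cramer's rule gives
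\[
\sum_{i=0}^n(-1)^i\det(\lambda_0,\dots,\widehat{\lambda_i},\dots,\lambda_n)\,\lambda_i=0 .
\]
If $e_i$ is a loop then the $i$th determinant is zero, since all the other forms vanish on the class of that loop. Dividing by $\lambda_0\cdots\lambda_n$ therefore shows that each relation is sent to zero. So every rose represents a non-zero class.
\end{proof}

We do not know whether $\partial\Jn$ has homology above dimension $n-2$.

\end{document}
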